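\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\emphdef}[1]{\textbf{\emph{#1}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\rat}{ratio}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\title{Polynomial-Size Sparsifiers for Cuts, Multicuts, and Flows\\
in Graphs with an Excluded Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given an undirected graph with edge capacities and $k$ terminals, a
sparsifier is a smaller graph on the same terminals that has approximately
the same cuts, multicuts, or multicommodity flows between them. We prove
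that every $K_h$-minor-free graph has a sparsifier with
$O_{h,\eps}(k^4\log k)$ vertices that preserves all three within a factor of
$1+\eps$. For cuts alone, $O_{h,\eps}(k^2\log^{O(1)}k)$ vertices suffice.

This answers a question of Andoni, Gupta, and Krauthgamer, with a polynomial
bound, for every proper minor-closed class. In this generality, the best
previous bound was doubly exponential in~$k$ even for cuts. The loss of
accuracy is necessary, since exact sparsifiers of polynomial size are known
not to exist.

The proof uses a skeleton and portals, as Cohen-Addad,
Colin de Verdi\`ere, and de Mesmay do for multicuts on surfaces, but in
graphs that have no embedding. Its main step shows that, after short
detours, a minor-free graph falls into $O(k)$ parts with a bounded number of
portals each.
\end{abstract}

\section{Introduction}

Replacing a large graph by a small one that behaves in the same way at a few
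distinguished vertices is a basic operation in the theory of cuts and flows.
A \emphdef{network} is an undirected graph $G$ with positive edge
capacities~$c$ and a set $T$ of $k$ vertices, the \emphdef{terminals}. Let
$F(G)$ be the set of demand vectors, indexed by the pairs of terminals, that
can be routed in~$G$ by a fractional multicommodity flow. A network $H$ with
the same terminals is a \emphdef{sparsifier of quality~$q$ for flows} if
$F(G)\subseteq F(H)\subseteq q\cdot F(G)$. It is a sparsifier of quality~$q$
\emphdef{for multicuts} if, for every set of pairs of terminals, the least
capacity of an edge set that disconnects all these pairs in~$H$ is between
$1$ and~$q$ times its value in~$G$. If this is only required for the pairs
separated by a bipartition of~$T$, then $H$ is a sparsifier \emphdef{for
cuts}. Each of the first two notions implies the third.

Andoni, Gupta, and Krauthgamer~\cite{AGK} asked for flow sparsifiers of
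quality $1+\eps$ whose size is bounded in terms of $k$ and~$\eps$, and
Krauthgamer and Mosenzon~\cite{KM} raised the problem again. Planar and
minor-free graphs have been a main testing ground for this
area~\cite{EGK,GHP,KPZ,CT25}. Chen and Tan~\cite{CT25} obtained small cut
sparsifiers for planar graphs, by an argument that depends on planar
duality. For graphs excluding an arbitrary fixed minor, we know of no bound
for cuts that improves on the doubly exponential one valid for all
graphs~\cite{HKNR}. We prove polynomial bounds for all three notions, with
exponents that depend neither on the excluded minor nor on the accuracy.

\begin{theorem}\label{T:main}
For every integer $h$ and every $\eps>0$, there is a constant $C$ with the
following property. Every $K_h$-minor-free network with $k\ge2$ terminals
has a sparsifier of quality $1+\eps$ with at most
\begin{enumerate}
\item[(a)] $C\,k^4\log k$ vertices, for flows, multicuts, and cuts simultaneously;
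\item[(b)] $C\,k^3\log k$ vertices, for multicuts;
\item[(c)] $C\,k^3\log^{O(1)}k$ vertices, for flows;
\item[(d)] $C\,k^2\log^{O(1)}k$ vertices, for cuts.
\end{enumerate}
\end{theorem}

\paragraph*{Comparison with existing lower bounds}
Known negative results explain the form of the statement.
\begin{enumerate}
\item \textbf{Approximation for cuts.} Exact cut sparsifiers may need
$2^{\Omega(k)}$ vertices, already for planar graphs~\cite{KPZ}. So none of
the four bounds holds for $\eps=0$.
\item \textbf{Approximation for flows.} Exact flow sparsifiers have no size
bound in terms of~$k$ at all, already for $K_7$-minor-free networks with six
terminals~\cite{KM}.
\item \textbf{Type of sparsifier.} Most constructions only identify vertices
of the input. In general graphs, such sparsifiers cannot preserve flows
within $1+\eps$ with bounded size~\cite{CT24}; see also~\cite{CTY}. Ours are
not of this type.
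\end{enumerate}

\paragraph*{Comparison with existing constructions}
If $H$ may contain only the terminals, quality $O(\log k/\log\log k)$ is
achievable for cuts and flows~\cite{Moi,LM}. Englert et al.~\cite{EGK}
improved this to a constant, depending on~$h$, for $K_h$-minor-free graphs.
Quality $1+\eps$ requires additional vertices, even for stars. Flow
sparsifiers of this quality and of polynomial size have been given for
special classes, such as quasi-bipartite networks~\cite{AGK} and planar
networks with all terminals on one face~\cite{GHP}. For cuts, graphs of
bounded treewidth have exact sparsifiers of linear size~\cite{CSWZ}.

The closest result to ours is that of Chen and Tan~\cite{CT25}: planar
networks have planar cut sparsifiers of quality $1+\eps$ and size
$k\cdot(\log k/\eps)^{O(1)}$. See also~\cite{FGM} for related dynamic
algorithms. For planar cuts, their bound is better than
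Theorem~\ref{T:main}(d). They turn cuts into dual paths and build on the
distance emulators of Chang, Krauthgamer, and Tan~\cite{CKT}. Small distance
emulators are also known for minor-free graphs~\cite{CC}, but without
duality they do not give cut sparsifiers. Finally, some sparsifiers for
flows~\cite{Chu} and for multicuts~\cite{Wah} apply to all graphs. Their
size depends on the total capacity at the terminals, which is not bounded in
terms of~$k$.

\paragraph*{Strategy and techniques}
Our construction resembles the approximation scheme of Cohen-Addad, Colin de
Verdi\`ere, and de Mesmay~\cite{CCM} for multicuts of embedded graphs. They
build a \emph{skeleton} of controlled length, space \emph{portals} evenly
along it in the manner of Arora~\cite{Aro}, and make a solution take detours
through the portals. The solution then breaks into pieces with few leaves.
Each piece can be replaced on its own, at a price that is exponential only
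in its number of leaves.

We break up the network itself. If a part of the network
communicates with the rest through a bounded number of portals, it can be
replaced by a network of bounded size. That size grows so quickly with the
number of portals that this number must be independent of~$k$.

Three new steps are needed. First, there is no surface in which to draw the
skeleton, so we use a greedy
construction controlled by the edge density of minors
(Section~\ref{S:skeleton}). Second, portals may accumulate in some places.
We show that these places are negligible, once $k$ well-chosen points have
been added to the terminals (Sections~\ref{S:anchors}
and~\ref{S:portals}). Third, we have to serve all cuts and flows at once. We
first serve any distribution of them on average (Section~\ref{S:average}).
We then conclude by a minimax argument, as in~\cite{Rac,Moi,EGK}, followed
by importance sampling, as in~\cite{AGK} (Section~\ref{S:sparsifier}).

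\paragraph*{General remarks}
The proof does not use the graph minor structure theorem.
Theorem~\ref{T:main} is about size only: we make no claim on the time needed
to find the sparsifier, which need not itself exclude a minor. In (b)
and~(d), the constant $C$ is explicit, and triply exponential in $1/\eps$
for fixed~$h$. In (a) and~(c), it comes from a compactness argument. We do
not know whether near-linear size is possible.

\section{Preliminaries}\label{S:prelim}

Connected components can be treated separately, so we assume that the input
is connected. We also assume $h\ge4$, so that subdividing edges creates no
$K_h$ minor, and $\eps\le1/20$. It is enough to obtain quality $1+O(\eps)$.

\subsection{Graphs with an excluded minor}

We use two properties of minor-free graphs.

\begin{theorem}[Kostochka~\cite{Kos}, Thomason~\cite{Tho}]\label{T:density}
There is a positive integer $a=h^{O(1)}$ such that every simple
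$K_h$-minor-free graph with $n$ vertices has at most $an$ edges.
\end{theorem}

\begin{theorem}[Klein, Plotkin, and Rao~\cite{KPR}; see also~\cite{FT}]\label{T:kpr}
There is $\beta=h^{O(1)}$, $\beta\ge1$, with the following property. For
every $K_h$-minor-free graph with edge lengths~$\ell$ and every $\Delta>0$,
there is a random partition of the vertices into clusters such that any two
vertices of a cluster are at distance at most~$\Delta$ in the graph, and
each edge~$e$ joins different clusters with probability at most
$\beta\ell(e)/\Delta$.
\end{theorem}

\subsection{Flows and lengths}

Given edge lengths $\ell$, we write $d_\ell$, or just $d$, for the shortest
path distance. The \emphdef{volume} of an edge $e$ is $c(e)\ell(e)$, and
$\vol=\vol(\ell)$ is the total volume. When an edge is subdivided, its
segments keep its capacity and share its length, so $\vol$ is unchanged.

Let $\lambda_G(s,t)$ be the capacity of a minimum $s$--$t$ cut. For a
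non-negative vector $D$ indexed by the pairs of terminals, let
$\mu_G(D)=\max\{\langle x,D\rangle : x\in F(G)\}$. Linear programming
duality gives the following two standard facts~\cite[Chapter~70]{Sch}:
\begin{gather}
\mu_G(D)=\min\{\vol(\ell) : \ell\ge0,\ d_\ell(s,t)\ge D(s,t)
\text{ for all }s,t\in T\},\label{E:dual}\\
x\in F(G)\iff \langle x,d_\ell|_T\rangle\le\vol(\ell)
\text{ for all }\ell\ge0\qquad(x\ge0).\label{E:feasible}
\end{gather}
Since $x(s,t)\le\lambda_G(s,t)$ for all $x\in F(G)$, we also have
\begin{equation}\label{E:lip}
|\mu_G(D)-\mu_G(D')|\le\sum_{\{s,t\}}\lambda_G(s,t)\,|D(s,t)-D'(s,t)|.
\end{equation}

\section{Labelings and overview}\label{S:overview}

\subsection{Labelings}

Multicuts and flows have a common description. A \emphdef{labeling} is a map
$\varphi$ from $T$ to a metric space $(M,d_M)$ of one of two kinds. It is
\emphdef{discrete} if $M$ is a finite set in which distinct points are at
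distance one. It is \emphdef{normed} if $M$ is some $\RR^m$ with the maximum
norm. Its \emphdef{extension cost} is
\[
\ext_G(\varphi)=\min\Bigl\{\sum_{uv\in E(G)}c(uv)\,d_M(f(u),f(v)) :
f\colon V(G)\to M,\ f|_T=\varphi\Bigr\}.
\]

\begin{lemma}\label{L:labelings}
If $\varphi$ is discrete, then $\ext_G(\varphi)$ is the capacity of a
minimum multicut for the pairs with distinct labels. If $\varphi$ is normed
and induces the pseudometric $D$ on~$T$, then $\ext_G(\varphi)=\mu_G(D)$. If
$\ext_G\le\ext_H\le q\cdot\ext_G$ on all discrete (respectively, normed)
labelings, then $H$ is a sparsifier of quality~$q$ for multicuts
(respectively, flows).
\end{lemma}
\begin{proof}
In the discrete case, the edges whose ends receive distinct labels form a
multicut. Conversely, after deleting a multicut, we can give each component
a single label. Hence the minimum multicut for any set of pairs is the least
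extension cost of a discrete labeling that separates these pairs. This
proves the claims on multicuts.

In the normed case, an extension $f$ gives lengths
$\ell(uv)=\|f(u)-f(v)\|$ that are feasible in~\eqref{E:dual}. Conversely, if
$\ell$ is feasible, each coordinate of~$\varphi$ is $1$-Lipschitz
for~$d_\ell$, and so has a $1$-Lipschitz extension to~$V(G)$. Together these
extensions cost at most $\vol(\ell)$. Thus $\ext_G(\varphi)=\mu_G(D)$.

Every pseudometric $D$ on~$T$ is induced by the normed labeling
$t\mapsto D(t,\cdot)$. So, for $x\in F(H)$, lengths $\ell$ on~$G$, and
$D=d_\ell|_T$, we get
$\langle x,D\rangle\le\mu_H(D)\le q\mu_G(D)\le q\vol(\ell)$.
By~\eqref{E:feasible}, $F(H)\subseteq qF(G)$. The inclusion
$F(G)\subseteq F(H)$ is proved in the same way.
\end{proof}

It follows that, for every labeling and all terminals $s\ne t$,
\begin{equation}\label{E:lower}
\ext_G(\varphi)\ge\lambda_G(s,t)\,d_M(\varphi(s),\varphi(t)).
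\end{equation}
Given networks $H_i$ on the same terminals and weights $\alpha_i>0$, let
$\sum_i\alpha_iH_i$ be the network obtained by scaling the capacities
of~$H_i$ by~$\alpha_i$ and gluing disjoint copies at the terminals. Its
extension cost is $\sum_i\alpha_i\ext_{H_i}$.

\subsection{Good decompositions}

Let $G$ be a network with positive edge lengths. A \emphdef{decomposition}
consists of a subdivision $G'$ of~$G$, a partition of $V(G')$ into
\emphdef{parts}, and a non-empty set $\Pi(P)\subseteq V(G')$ of
\emphdef{portals} for each part~$P$. The portals of~$P$ need not lie in~$P$.
Let $b(u)$ be the total capacity of the edges that join $u$ to other parts,
and let $b(P)=\sum_{u\in P}b(u)$. The decomposition is
\emphdef{$(K,\eps)$-good} if the following conditions hold.
\begin{enumerate}
\item\label{c:size}\textbf{[size]} There are at most $Kk$ parts, each with at most $K$ portals.
\item\label{c:term}\textbf{[terminals]} If $P$ contains a terminal~$t$, then $\Pi(P)=\{t\}$.
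\item\label{c:detour}\textbf{[detours]} $\sum_P\sum_{u\in P}b(u)\,d(u,\Pi(P))\le\eps\vol$.
\item\label{c:spread}\textbf{[spread]} $\sum_P b(P)\diam\Pi(P)\le K\vol$.
\end{enumerate}

The core of the paper is the following result.

\begin{proposition}\label{P:decomposition}
For some integer $K=h^{O(1)}2^{O(1/\eps)}$, every connected $K_h$-minor-free
network with positive edge lengths has a $(K,\eps)$-good decomposition.
\end{proposition}

\subsection{Overview for the construction of the decomposition}

An edge $e$ can afford a detour of length $x$ if it is cut with probability
$O(\eps\ell(e)/x)$. We use two kinds of such cuts. One is the partition of
Theorem~\ref{T:kpr}, with $\Delta$ much larger than the distance to the
portals. The other is the boundary of a neighborhood of the portals, whose
radius has a uniformly distributed logarithm.

We first enlarge $T$ to a set $Z$ of anchors. As in the work on
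$0$-extensions and Lipschitz extensions~\cite{CKR,LN}, we slice the graph
into bands according to the distance to~$Z$. Each band gets a skeleton made
of short trees, and all the skeleta together need only $O(k)$ portals. A
cluster that avoids the skeleton sees few trees, and so needs few portals.
The neighborhood of the skeleton is cut into much smaller clusters. Some of
these may be close to many portals, but this happens in far fewer than~$k$
places. By the choice of~$Z$, each such place carries at most a $1/k$
fraction of the volume, so we can afford to treat these places crudely.

\section{Anchors}\label{S:anchors}

In this section, we view $G$ as a compact metric space in which each edge
$e$ is a segment of length $\ell(e)$, with its volume spread uniformly along
it. The following is a variant of the density nets of~\cite{CDG}.

\begin{proposition}\label{P:anchors}
There is a set $Z\supseteq T$ of at most $2k$ points, called
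\emphdef{anchors}, such that for every point~$p$, the closed ball with
center $p$ and radius $d(p,Z)/2$ has volume at most $\vol/k$.
\end{proposition}
\begin{proof}
Let $s(p)>0$ be the least radius of a closed ball around $p$ with volume at
least $\vol/k$. The function $s$ is $1$-Lipschitz. Spheres are finite sets,
so the open ball of radius $s(p)$ has the same volume as the closed one.

We choose points greedily. A point $p$ is a candidate if
$d(p,z)\ge s(p)+s(z)$ for every $z$ chosen so far. As long as the compact set
of candidates is non-empty, we choose a candidate minimizing~$s$. The open
balls of radius $s(z)$ around the chosen points are disjoint, so at most $k$
points are chosen. Let $Z$ consist of these points and of the terminals.

For any point $p$, let $z$ be the chosen point after which $p$ was no longer
a candidate. Then $s(z)\le s(p)$, so $d(p,Z)\le d(p,z)<2s(p)$.
\end{proof}

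We will look at the anchors at many scales, and need a bound that does not
depend on the number of scales. Let $\Lambda=e^{1/\eps}>20$. Given $r_0>0$,
put $r_i=\Lambda^ir_0$. Let $Y_0=Z$ and, for $i\ge1$, let $Y_i$ be a maximal
subset of $Y_{i-1}$ whose points are pairwise more than $r_i$ apart. A point
of $Y_i$ is \emphdef{isolated} in $Y_i$ if no other point of $Y_i$ is within
distance $10\Lambda r_i$. Let $Y'_i$ be the set of non-isolated points
of~$Y_i$.

\begin{lemma}\label{L:nets}
Every anchor is within distance $2r_i$ of~$Y_i$, and $\sum_i|Y'_i|\le8k$.
\end{lemma}
\begin{proof}
The first claim holds because $r_1+\dots+r_i\le2r_i$. For the second, map
each point of $Y'_i\cap Y_{i+2}$ to another point of $Y_i$ within distance
$10\Lambda r_i$. The points of $Y_{i+2}$ are more than $20\Lambda r_i$ apart,
so this map is injective and takes its values in $Y_i\setminus Y_{i+2}$.
Hence $|Y'_i|\le2(|Y_i|-|Y_{i+2}|)$, and the sum is at most $4|Z|$.
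\end{proof}

\section{Building a skeleton}\label{S:skeleton}

A \emphdef{skeleton} is a family of vertex-disjoint trees in the graph. Let
$S$ be the set of their vertices. A vertex $v\notin S$ \emphdef{sees} a tree
\emphdef{within distance~$x$} if some path of length at most $x$ goes from
$v$ to that tree and has only its last vertex in~$S$.

\begin{proposition}\label{P:skeleton}
Let $Y$ be a set of vertices of a $K_h$-minor-free graph with edge lengths,
and let $R>0$. There is a skeleton with $Y\subseteq S$, made of at most
$2|Y|$ trees of length at most $6aR$ each, and there are at most $2|Y|$ sets
of its trees, called \emphdef{bundles}, such that:
\begin{itemize}
\item each bundle has at most $4a^3+1$ trees, and the vertices of these trees
are pairwise at distance at most $22aR$;
\item if a vertex $v\notin S$ sees some trees within distance~$R$, then one
bundle contains all of them.
\end{itemize}
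\end{proposition}

The first half of the proof is a metric version of the closure lemma of
Drange et al.~\cite{Dra}.

\begin{proof}
\textbf{The trees.} Start with one single-vertex tree for each vertex
of~$Y$. While some $v\notin S$ sees at least $2a$ trees within
distance~$3R$, choose witnessing paths to $2a$ of these trees, delete their
last vertices, and add a spanning tree of their union to the skeleton. The
new tree has length at most $6aR$. It is disjoint from the earlier trees and
adjacent to at least $2a$ of them.

After $j$ steps, contracting the trees gives a simple minor with $|Y|+j$
vertices and at least $2aj$ edges. Theorem~\ref{T:density} implies
$j\le|Y|$. So the process stops with at most $2|Y|$ trees, and then every
vertex outside $S$ sees fewer than $2a$ trees within distance~$3R$.

\textbf{The bundles.} Let $\Gamma$ be the graph on the trees in which two
trees are adjacent if some vertex sees both within distance~$R$. For each
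edge $e$ of~$\Gamma$, fix such a vertex $v_e$ and two witnessing paths. Let
$U_e$ be the set of vertices of these paths outside~$S$. It is connected, and
adjacent to both ends of~$e$.

If $U_e$ meets $U_{e'}$, we can walk from $v_e$ to a common vertex, then
to~$v_{e'}$, and then to either end of~$e'$. So $v_e$ sees both ends of $e'$
within distance~$3R$. Therefore $U_e$ meets at most $2a^2$ of the
sets~$U_{e'}$, including itself.

Consider a subgraph of $\Gamma$ with $n$ vertices and $m$ edges. We can
greedily select at least $m/(2a^2)$ of its edges whose sets $U_e$ are
pairwise disjoint. The selected edges form a minor of the original graph, so
$m\le2a^3n$. Thus every subgraph of $\Gamma$ has a vertex of degree at
most~$4a^3$, and the trees can be ordered so that each has at most $4a^3$
later neighbors in~$\Gamma$.

Each tree forms a bundle together with its later neighbors. Two vertices of
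a bundle are at distance at most $3\cdot6aR+2\cdot2R\le22aR$. The trees that
a vertex sees within distance $R$ form a clique of~$\Gamma$, so they all
belong to the bundle of the earliest one.
\end{proof}

\section{Parts with few portals}\label{S:portals}

In this section, we prove Proposition~\ref{P:decomposition} by a random
construction.

\subsection{The construction}

Let $Z$ be given by Proposition~\ref{P:anchors}. Choose $\delta_0>0$ so small
that the anchors are pairwise more than $10\Lambda\delta_0$ apart. Let $G'$
be a subdivision of~$G$ in which every anchor is a vertex and every edge has
length at most $\eps\delta_0/(40\beta\Lambda^2)$. For each vertex~$v$, put
\[
\delta(v)=\max\{d(v,Z),\delta_0\}.
\]

\paragraph*{Bands.}
Choose $\theta\in[0,1)$ uniformly at random and let
$r_0=\Lambda^{-\theta}\delta_0$. Define $r_i$, $Y_i$, and $Y'_i$ as in
Section~\ref{S:anchors}. The \emphdef{bands}
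$B_i=\{v : r_i\le\delta(v)<r_{i+1}\}$, $i\ge0$, partition $V(G')$. For
$v\in B_i$, let $y(v)$ be a point of $Y_i$ closest to~$v$. By
Lemma~\ref{L:nets},
\begin{equation}\label{E:anchor}
d(v,y(v))\le3\delta(v)<3\Lambda r_i.
\end{equation}

We call $v\in B_i$ \emphdef{simple} if $y(v)$ is isolated in~$Y_i$. For each
anchor~$z$, the simple vertices with $y(v)=z$, from all bands, form one part,
whose only portal is~$z$. All vertices of $B_0$ are simple, by the choice
of~$\delta_0$. Hence Condition~\ref{c:term} holds, and $\delta(v)=d(v,Z)$ for
every non-simple vertex.

We now handle the non-simple vertices of one band~$B_i$. We drop the
index~$i$ and put
\[
r=r_i,\qquad \Delta=\frac{\beta\Lambda r}{\eps},\qquad R=\Delta+3\Lambda r,
\qquad \sigma=\frac r{40},\qquad \tau=\frac{\eps\sigma}{\beta\Lambda}.
\]
The ratios between these five numbers depend only on $h$ and~$\eps$. Every
edge of $G'$ has length at most~$\tau$, since $r>\delta_0/\Lambda$.

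\paragraph*{Skeleton and portals.}
Apply Proposition~\ref{P:skeleton} to $G'$, $Y'_i$, and~$R$.
By~\eqref{E:anchor}, every non-simple vertex $v$ of the band satisfies
$d(v,S)\le3\delta(v)$. Walking around each tree, mark at most
$n_0=1+12aR/\tau$ of its vertices, so that each vertex of the tree is within
distance $\tau$ of a marked vertex of that tree. Let $X=X_i$ be the set of
marked vertices. By Lemma~\ref{L:nets},
\begin{equation}\label{E:count}
\sum_i|X_i|\le16n_0k.
\end{equation}
A vertex $x\in X$ is \emphdef{crowded} if more than
$L=32n_0\beta\Lambda/\eps^2$ vertices of $X$ are within distance $3\sigma$
of~$x$. Everything defined so far is a function of~$\theta$.

We now make three independent random choices:
\begin{itemize}
\item a radius $\rho=\Lambda^{\theta'}\tau$, with $\theta'$ uniform in
$[0,1)$, so that $\rho$ has density $\eps/x$ at $x\in[\tau,\Lambda\tau)$;
\item a \emphdef{coarse partition}, given by Theorem~\ref{T:kpr} for the graph
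$G'-S$ and the bound~$\Delta$;
\item a \emphdef{fine partition}, given by Theorem~\ref{T:kpr} for the graph
$G'$ and the bound~$\sigma$.
\end{itemize}
A non-simple vertex $v$ of the band is \emphdef{far} if $d(v,S)>\rho$, and
\emphdef{near} otherwise.

\paragraph*{Far vertices.}
Let $Q$ be a coarse cluster that contains far vertices, and fix $v_Q\in Q$.
Any far vertex $v\in Q$ can be reached from $v_Q$ by a path of length at
most $\Delta$ in $G'-S$. Continuing along a shortest path from $v$ to~$S$
shows that $v_Q$ sees, within distance~$R$, a tree closest to~$v$. Choose a
bundle that contains all trees seen by $v_Q$ within distance~$R$, and assign
all far vertices of $Q$ to it.

The vertices assigned to a given bundle form one part. Its portals are the
marked vertices of the trees of the bundle. Thus a far vertex $v$ in a
part~$P$ satisfies
\begin{equation}\label{E:close}
d(v,\Pi(P))\le d(v,S)+\tau.
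\end{equation}

\paragraph*{Near vertices.}
For a near vertex~$v$, let $x(v)$ be a vertex of $X$ closest to~$v$. We have
$d(v,x(v))\le\rho+\tau\le2\Lambda\tau\le\sigma$. For each fine cluster $Q$
that contains near vertices, fix one of them,~$v_Q$, and assign all of them
to~$x(v_Q)$. If $v$ is assigned to~$x$, then $d(v,x)\le2\sigma$ and
$d(x(v),x)\le3\sigma$.

The vertices assigned to a given $x\in X$ form one part~$P$. If $x$ is not
crowded, $\Pi(P)$ consists of the vertices of $X$ within distance $3\sigma$
of~$x$. Then \eqref{E:close} holds for every $v\in P$. If $x$ is crowded, we
put $\Pi(P)=\{x\}$.

\subsection{Crowded places are negligible}

A non-simple vertex of a band is \emphdef{bad} if it is within distance
$2\sigma$ of a crowded vertex of the set $X$ of that band. This depends only
on~$\theta$. A non-simple vertex that is not bad always
satisfies~\eqref{E:close}.

\begin{lemma}\label{L:bad}
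For every $\theta$, the edges with a bad endpoint have total volume at most
$\eps^2\vol/(2\beta\Lambda)$.
\end{lemma}
\begin{proof}
For one band, let $W$ be a maximal set of crowded vertices that are pairwise
more than $6\sigma$ apart. The balls of radius $3\sigma$ around them are
disjoint, so $|W|\le|X|/L$. Every bad vertex of the band is within distance
$8\sigma$ of~$W$.

Let $w\in W$, and suppose that a bad vertex $v$ of the band is within
distance $8\sigma$ of~$w$. All edges with an endpoint within distance
$8\sigma$ of $w$ lie in the ball around $v$ of radius
$17\sigma\le r/2\le d(v,Z)/2$. By Proposition~\ref{P:anchors}, their volume is
at most $\vol/k$. Summing over $w$ and over the bands, and
using~\eqref{E:count}, we obtain the bound $16n_0\vol/L$, as claimed.
\end{proof}

\subsection{Proof of Proposition~\ref{P:decomposition}}

\begin{proof}
\textbf{Size.} There is at most one part for each anchor, each bundle, and
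each marked vertex of each band. This makes at most $2k+16k+16n_0k$ parts.
Each has at most $\max\{(4a^3+1)n_0,L\}$ portals.

\textbf{Detours.} Consider an ordered pair $(u,v)$ joined by an edge of~$G'$
of length~$\ell$, and let $P$ be the part of~$u$. The \emph{detour} of
$(u,v)$ is $d(u,\Pi(P))$ if $v\notin P$, and zero otherwise. The left-hand
side of Condition~\ref{c:detour} is the sum of all detours, weighted by
capacity. In every outcome, $d(u,\Pi(P))\le4\delta(u)$; this follows from
\eqref{E:anchor}, from \eqref{E:close}, or from the bound~$2\sigma$.

The function $\delta$ is $1$-Lipschitz and $\delta(v)\ge\delta(u)/2$. So $u$
and $v$ lie in different bands with probability at most
\begin{equation}\label{E:bands}
\frac{|\ln\delta(u)-\ln\delta(v)|}{\ln\Lambda}\le\frac{2\eps\ell}{\delta(u)}.
\end{equation}
This event contributes at most $8\eps\ell$ to the expected detour.

Now fix a value of $\theta$ for which $u$ and $v$ are in the same band.
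By~\eqref{E:anchor}, $d(y(u),y(v))<7\Lambda r$. So if one of the two vertices
is simple, then $y(u)=y(v)$ and they are in the same part. Otherwise, they
can be in different parts only if one of the following events occurs. For
each event, we first bound the contribution of the outcomes in which $u$
satisfies~\eqref{E:close}.
\begin{itemize}
\item \emph{One vertex is near and the other is far.} Then $\rho$ lies between
$d(u,S)$ and $d(v,S)$, which is a fixed interval of length at most~$\ell$.
The detour is at most $\rho+\ell+\tau\le3\rho$. Integrating $3x$ against the
density $\eps/x$ gives a contribution of at most $3\eps\ell$. The event has
probability at most $\eps\ell/\tau$.
\item \emph{Both are far, in different coarse clusters.} This has probability
at most $\beta\ell/\Delta$, and the detour is at most $4\Lambda r$. The
contribution is at most $4\eps\ell$.
\item \emph{Both are near, in different fine clusters.} This has probability
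at most $\beta\ell/\sigma$, and the detour is at most $2\Lambda\tau$. The
contribution is at most $2\eps\ell$.
\end{itemize}
Each of the three probabilities is at most $\eps\ell/\tau$, so
\begin{equation}\label{E:cut}
\Pr[v\notin P\mid\theta]\le\ell/\tau.
\end{equation}
If $u$ violates~\eqref{E:close}, then $u$ is bad and the detour is at
most~$2\sigma$. By~\eqref{E:cut}, such outcomes contribute at most
$2\sigma\ell/\tau=2\beta\Lambda\ell/\eps$, and only when $u$ is bad.

We sum over both orientations of all edges and apply Lemma~\ref{L:bad}. The
left-hand side of Condition~\ref{c:detour} has expectation at most
\[
2\cdot17\eps\vol+2\cdot\frac{2\beta\Lambda}{\eps}\cdot
\frac{\eps^2\vol}{2\beta\Lambda}=36\eps\vol.
\]

\textbf{Spread.} Let $A=22aR/r$, which depends only on $h$ and~$\eps$. If
$u\in B_i$ lies in the part~$P$, then $\diam\Pi(P)\le Ar_i\le A\delta(u)$. By
\eqref{E:bands} and~\eqref{E:cut}, the left-hand side of
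Condition~\ref{c:spread} has expectation at most $2A(2\eps+r/\tau)\vol$.

By Markov's inequality, in some outcome both left-hand sides are at most
three times these bounds. All of $n_0$, $L$, $A$, and $r/\tau$ are at most
$h^{O(1)}2^{O(1/\eps)}$. Running the construction with $\eps/108$ in place
of~$\eps$ completes the proof.
\end{proof}

\section{Linear-size networks that are accurate on average}\label{S:average}

From now on, $G$ is the input network. For a non-constant labeling~$\varphi$,
let $\rat_H(\varphi)=\ext_H(\varphi)/\ext_G(\varphi)$. The denominator is
positive by~\eqref{E:lower}.

\begin{proposition}\label{P:average}
There is $C_0=C_0(h,\eps)$ such that the following holds. For every
probability distribution $p$ on a finite set $\Phi$ of non-constant labelings,
there is a network $H$ with at most $C_0k$ vertices such that
\[
\rat_H(\varphi)\ge1-\eps\quad\text{for all }\varphi\in\Phi,
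\qquad\text{and}\qquad
\sum_{\varphi\in\Phi}p(\varphi)\rat_H(\varphi)\le1+7\eps.
\]
\end{proposition}

The parts will be replaced using the next lemma. A network is
\emphdef{$(K,\eta)$-regular} if it has at most $K$ terminals and, for some
$b>0$, the edges incident to terminals have total capacity at most~$2b$ and
every two terminals are joined by an edge of capacity at least~$\eta b$.

\begin{lemma}\label{L:replace}
There is $m_0=m_0(K,\eta,\eps)$ such that, for every $(K,\eta)$-regular
network~$N$, some network $N'$ with the same terminals and at most $m_0$
vertices satisfies $(1-\eps)\ext_N\le\ext_{N'}\le(1+\eps)\ext_N$ on all
labelings. If only discrete labelings are considered, we can take
$m_0=K^{K^K}$.
\end{lemma}
\begin{proof}
A network with one terminal can be replaced by a single vertex. Otherwise,
we may assume that $b=1$ and that the terminals are $1,\dots,j$, where
$2\le j\le K$. By Lemma~\ref{L:labelings} and homogeneity, $\ext_N$ is
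determined by the following \emph{signature}: its values on the non-trivial
partitions of the terminals, and the function $\mu_N$ on the compact set of
pseudometrics whose largest entry is one.

All values in the signature lie between $\eta$ and~$K^2$. By~\eqref{E:lip},
$\mu_N$ is $K^2$-Lipschitz for the maximum norm. By the Arzel\`a--Ascoli
theorem, the signatures of all such networks form a totally bounded set for
the uniform distance. So there is a finite list of such networks that
contains, for every~$N$, a network $N'$ whose signature is within $\eps\eta$
of that of~$N$. Let $m_0$ be the largest number of vertices in these lists,
over all $j\le K$.

For the last claim, we argue as in~\cite{HKNR}. Fix an optimal extension of
each of the at most $K^K$ discrete labelings with values in $\{1,\dots,K\}$.
Identify the vertices on which all these extensions agree. This preserves
the extension cost of every discrete labeling.
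\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:average}]
For $\varphi\in\Phi$, let $f_\varphi$ be an optimal extension to~$G$, and let
$d_\varphi$ be the metric of its label space. Define a pseudometric on $V(G)$
by
\[
\bar d(u,v)=\sum_{\varphi\in\Phi}p(\varphi)\,
\frac{d_\varphi(f_\varphi(u),f_\varphi(v))}{\ext_G(\varphi)}.
\]
Then $\sum_{uv\in E(G)}c(uv)\bar d(u,v)=1$. Choose positive lengths
$\ell(uv)\ge\bar d(u,v)$ with $\vol\le1+\eps$. Take a $(K,\eps)$-good
decomposition from Proposition~\ref{P:decomposition}, and let $\eta=\eps/K^3$.

\textbf{Detours through the portals.} For each part~$P$, let $N_P$ consist of
$G'[P]$ and of a new copy of each portal of~$P$. Join every two of these
copies by an edge of capacity $\eta b(P)$. Note that $b(P)>0$, because $G'$ is
connected and the terminals lie in distinct parts.

For each edge $uv$ of $G'$ with $u\in P$ and $v\in P'\ne P$, let $x\in\Pi(P)$ be
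closest to~$u$ and let $x'\in\Pi(P')$ be closest to~$v$. Add three edges of
capacity $c(uv)$: one in $N_P$ from $u$ to the copy of~$x$, one in $N_{P'}$
from $v$ to the copy of~$x'$, and a \emph{link} between the two copies.
Finally, if $P$ contains a terminal~$t$, contract all of $N_P$ into the single
vertex~$t$. By Condition~\ref{c:term}, no two terminals are identified. Call
the resulting network~$H_0$.

Each edge of $G'$ has been kept or replaced by its own path of the same
capacity, and then some edges have been added and some vertices identified.
None of these operations decreases an extension cost, and neither does
subdivision. So $\rat_{H_0}\ge1$.

\textbf{Average cost.} Give each vertex $w$ of $H_0$ a position $\hat w$
in~$G'$. A vertex of $G'$ keeps its position, a copy of a portal is placed at
that portal, and a contracted part is placed at its terminal. The three edges
that replace $uv$ have total length at most $\ell(uv)+2d(u,x)+2d(v,x')$. By
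Conditions \ref{c:detour} and~\ref{c:spread},
\begin{equation}\label{E:volume}
\sum_{ww'\in E(H_0)}c(ww')\,d(\hat w,\hat w')\le
\vol+2\eps\vol+\eta K^2\cdot K\vol=(1+3\eps)\vol.
\end{equation}

Choose a uniformly random point on each edge of~$G$. Let
$\pi\colon V(G')\to V(G)$ fix $V(G)$ and send each subdivision vertex to the end
of its edge that lies on the same side of this point. An edge $e'$ of $G'$
inside the edge $uv$ of~$G$ has its ends separated by $\pi$ with probability
$\ell(e')/\ell(uv)$. Since $\bar d(u,v)\le\ell(uv)$, the triangle inequality
gives $\mathbb E[\bar d(\pi(y),\pi(y'))]\le d(y,y')$ for all $y,y'\in V(G')$.
The map $w\mapsto f_\varphi(\pi(\hat w))$ extends $\varphi$ to~$H_0$. Taking
expectations and using~\eqref{E:volume}, we get
\[
\sum_{\varphi\in\Phi}p(\varphi)\rat_{H_0}(\varphi)\le(1+3\eps)(1+\eps).
\]

\textbf{Replacing the parts.} Each uncontracted $N_P$ meets the rest of $H_0$
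only in its copies of portals. With these as terminals, it is
$(K,\eta)$-regular, for $b=b(P)$. Replace it using Lemma~\ref{L:replace}, and
let $H$ be the result. It has at most $m_0Kk$ vertices.

The value $\ext_{H_0}(\varphi)$ is the minimum, over all ways of labeling the
copies of portals, of the cost of the links plus the extension costs of the
networks~$N_P$. So the replacements change it by a factor between $1-\eps$
and $1+\eps$. Since $(1+3\eps)(1+\eps)^2\le1+7\eps$, the proposition follows.
\end{proof}

\section{The sparsifier}\label{S:sparsifier}

The sparsifier is a weighted sum of polynomially many networks given by
Proposition~\ref{P:average}. We first reduce to finitely many labelings.

\begin{lemma}\label{L:tests}
There is a set $\Phi$ of non-constant labelings, with
$\log|\Phi|=O(k^2\log(k/\eps))$, that contains a discrete labeling for each
non-trivial partition of~$T$ and has the following property. If
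$|\rat_H-1|\le\gamma\le1$ on~$\Phi$, then $|\rat_H-1|\le\gamma+\eps$ on all
non-constant labelings.
\end{lemma}
\begin{proof}
There are at most $k^k$ partitions. For normed labelings, it suffices to
consider the pseudometrics $D$ with $\mu_G(D)=1$. By~\eqref{E:lower}, the
vector with entries $\lambda_G(s,t)D(s,t)$ then lies in the unit cube. Divide
this cube into cubes of side at most $\eps/k^2$. For each small cube that
contains such a vector, add one corresponding labeling to~$\Phi$.

Since $\Phi$ contains all bipartitions, the hypothesis implies
$\lambda_H\le2\lambda_G$. By~\eqref{E:lip}, $\mu_H$ varies by at most $\eps$
within a small cube.
\end{proof}

Next, we bound the influence of one network in a sum. Fix a Gomory--Hu tree
of $G$ for the terminals~\cite[Section~15.4]{Sch}. This is a tree
$\mathcal T$ with vertex set~$T$ such that, for each edge $e=st$, the
bipartition of $T$ given by $\mathcal T-e$ is induced by a minimum $s$--$t$ cut
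of~$G$. Let $\chi_e\in\Phi$ be the discrete labeling for this bipartition, so
that $\ext_G(\chi_e)=\lambda_G(s,t)$.

\begin{lemma}\label{L:sensitivity}
For every network $H$ with terminals $T$ and every non-constant
labeling~$\varphi$, we have
$\rat_H(\varphi)\le\sum_{e\in E(\mathcal T)}\rat_H(\chi_e)$.
\end{lemma}
\begin{proof}
For $e=st$, let $d_e=d_M(\varphi(s),\varphi(t))$. By~\eqref{E:lower},
$\ext_G(\varphi)\ge d_e\ext_G(\chi_e)$ for every~$e$. So it suffices to prove
that $\ext_H(\varphi)\le\sum_ed_e\ext_H(\chi_e)$.

If $\varphi$ is discrete, take a minimum cut of $H$ for each $\chi_e$ with
$d_e=1$. The union of these cuts separates any two terminals with distinct
labels, because the path between them in $\mathcal T$ contains such an edge.

If $\varphi$ is normed and induces~$D$, let $x\in F(H)$. The total demand of
$x$ across the bipartition $\chi_e$ is at most $\ext_H(\chi_e)$. The triangle
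inequality along the paths of $\mathcal T$ gives
$\langle x,D\rangle\le\sum_ed_e\ext_H(\chi_e)$.
\end{proof}

Parts (c) and~(d) also use the following result.

\begin{theorem}[Jambulapati, Lee, Liu, and Sidford~\cite{JLLS}]\label{T:norms}
For any finite family of norms $N_i$ on~$\RR^n$, there are weights $w_i\ge0$,
of which at most $\eps^{-2}n\log^{O(1)}(n/\eps)$ are non-zero, such that
$\sum_iw_iN_i$ is within a factor $1\pm\eps$ of $\sum_iN_i$ everywhere.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:main}]
\textbf{A convex combination.} Let $\Phi$ be given by Lemma~\ref{L:tests}.
Consider the networks with at most $C_0k$ vertices whose ratio is at least
$1-\eps$ on~$\Phi$. Let $\mathcal K\subseteq\RR^\Phi$ be the convex hull of
their ratio vectors.

Suppose that $\mathcal K$ misses the open convex set of vectors whose entries
are all less than $1+8\eps$. A separating hyperplane then has a non-negative
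normal vector, which we can scale to a probability distribution $p$ with
$\langle p,y\rangle\ge1+8\eps$ for all $y\in\mathcal K$. This contradicts
Proposition~\ref{P:average}. So there is a finite sum
$H^*=\sum_i\alpha_iH_i$, where each $H_i$ has at most $C_0k$ vertices, such that
$1-\eps\le\rat_{H^*}\le1+8\eps$ on~$\Phi$.

\textbf{Sampling.} Let $s_i=\alpha_i\sum_e\rat_{H_i}(\chi_e)$ and
$s=\sum_is_i$. Then $s\le(k-1)(1+8\eps)\le2k$. Draw $m$ independent indices
$i_1,\dots,i_m$, choosing $i$ with probability $s_i/s$, and put
\[
H=\sum_{j=1}^m\frac{s\,\alpha_{i_j}}{m\,s_{i_j}}\,H_{i_j}.
\]
For $\varphi\in\Phi$, the number $\rat_H(\varphi)$ is a sum of $m$ independent
terms, and its mean is $\rat_{H^*}(\varphi)\ge1/2$. By
Lemma~\ref{L:sensitivity}, each term lies in $[0,2k/m]$. By the Chernoff
bound, the sum is within a factor $1\pm\eps$ of its mean, except with
probability at most $2\exp(-\eps^2m/(12k))$.

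Hence, for some $m=O(\eps^{-2}k\log(2|\Phi|))$, there is an outcome in which
$|\rat_H-1|\le10\eps$ on all of~$\Phi$. By Lemma~\ref{L:tests},
$|\rat_H-1|\le11\eps$ on all non-constant labelings. Divide all capacities by
$1-11\eps$. By Lemma~\ref{L:labelings}, the result is a sparsifier of quality
$1+O(\eps)$ for flows and multicuts, and hence for cuts. It has at most
$mC_0k$ vertices, which proves~(a).

For~(b), we use the same argument with only the at most $k^k$ discrete
labelings of~$\Phi$.

\textbf{Flows alone and cuts alone.} By Lemma~\ref{L:tests},
$|\rat_{H^*}-1|\le9\eps$ on all non-constant labelings. For~(c), apply
Theorem~\ref{T:norms} to the functions $D\mapsto\alpha_i\mu_{H_i}(|D|)$ on
$\RR^{\binom k2}$, where $|D|$ is taken entrywise. These are norms, because
the terminals are connected in each~$H_i$. The network
$\sum_iw_i\alpha_iH_i$ then has the same extension costs as~$H^*$, within a
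factor $1\pm\eps$, on all normed labelings. It has
$O_{h,\eps}(k^3\log^{O(1)}k)$ vertices, and we rescale it as above.

For~(d), apply Theorem~\ref{T:norms} to the functions
$x\mapsto\alpha_i\ext_{H_i}(x)$, where $x\in\RR^T$ is viewed as a normed
labeling. These are norms on $\RR^T$ modulo the constant vectors. By the
max-flow min-cut theorem, the extension cost of the indicator vector of a set
of terminals is the capacity of a minimum cut between that set and the other
terminals. So $\sum_iw_i\alpha_iH_i$, rescaled, is a sparsifier of quality
$1+O(\eps)$ for cuts, with $O_{h,\eps}(k^2\log^{O(1)}k)$ vertices.

In (b) and~(d), the network $H^*$ only has to be accurate on discrete
labelings, so the explicit value of $m_0$ in Lemma~\ref{L:replace} applies.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AGK} A.~Andoni, A.~Gupta, and R.~Krauthgamer, \emph{Towards
$(1+\eps)$-approximate flow sparsifiers}, Proc.\ SODA, 2014.
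\bibitem{Aro} S.~Arora, \emph{Polynomial time approximation schemes for
Euclidean traveling salesman and other geometric problems}, J.~ACM, 45 (1998).
\bibitem{CKR} G.~C\u{a}linescu, H.~Karloff, and Y.~Rabani, \emph{Approximation
algorithms for the $0$-extension problem}, Proc.\ SODA, 2001.
\bibitem{CDG} T.-H.~H. Chan, M.~Dinitz, and A.~Gupta, \emph{Spanners with
slack}, Proc.\ ESA, 2006.
\bibitem{CC} H.-C. Chang and J.~Conroy, \emph{Distance approximating minors for
planar and minor-free graphs}, Proc.\ FOCS, 2025.
\bibitem{CKT} H.-C. Chang, R.~Krauthgamer, and Z.~Tan, \emph{Near-linear
$\eps$-emulators for planar graphs}, arXiv:2206.10681. Preliminary version in
Proc.\ STOC, 2022.
\bibitem{CSWZ} S.~Chaudhuri, K.~V. Subrahmanyam, F.~Wagner, and C.~D.
Zaroliagis, \emph{Computing mimicking networks}, Algorithmica, 26 (2000).
\bibitem{CT24} Y.~Chen and Z.~Tan, \emph{On $(1+\eps)$-approximate flow
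sparsifiers}, Proc.\ SODA, 2024. arXiv:2310.07857.
\bibitem{CT25} Y.~Chen and Z.~Tan, \emph{Cut-preserving vertex sparsifiers for
planar and quasi-bipartite graphs}, Proc.\ ICALP, 2025. arXiv:2407.10852.
\bibitem{CTY} Y.~Chen, Z.~Tan, and M.~Yang, \emph{Lower bounds on flow
sparsifiers with Steiner nodes}, arXiv:2602.12645, 2026.
\bibitem{Chu} J.~Chuzhoy, \emph{On vertex sparsifiers with Steiner nodes},
Proc.\ STOC, 2012.
\bibitem{CCM} V.~Cohen-Addad, \'E.~Colin de Verdi\`ere, and A.~de Mesmay,
\emph{A near-linear approximation scheme for multicuts of embedded graphs with
a fixed number of terminals}, Proc.\ SODA, 2018. arXiv:1611.02966.
\bibitem{Dra} P.~G. Drange et al., \emph{Kernelization and sparseness: the case
of dominating set}, Proc.\ STACS, 2016.
\bibitem{EGK} M.~Englert, A.~Gupta, R.~Krauthgamer, H.~R\"acke,
I.~Talgam-Cohen, and K.~Talwar, \emph{Vertex sparsifiers: new results from old
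techniques}, SIAM J.\ Comput., 43 (2014).
\bibitem{FT} J.~Fakcharoenphol and K.~Talwar, \emph{An improved decomposition
theorem for graphs excluding a fixed minor}, Proc.\ RANDOM-APPROX, 2003.
\bibitem{FGM} A.~Filtser, G.~Goranci, A.~Momeni, N.~Patel, and M.~Probst
Gutenberg, \emph{Fully dynamic all-pairs min cuts on planar graphs via planar
pattern emulators}, arXiv:2610.38730, 2026.
\bibitem{GHP} G.~Goranci, M.~Henzinger, and P.~Peng, \emph{Improved guarantees
for vertex sparsification in planar graphs}, SIAM J.\ Discrete Math., 34 (2020).
\bibitem{HKNR} T.~Hagerup, J.~Katajainen, N.~Nishimura, and P.~Ragde,
\emph{Characterizing multiterminal flow networks and computing flows in networks
of small treewidth}, J.\ Comput.\ System Sci., 57 (1998).
\bibitem{JLLS} A.~Jambulapati, J.~R. Lee, Y.~P. Liu, and A.~Sidford,
\emph{Sparsifying sums of norms}, Proc.\ FOCS, 2023.
\bibitem{KPZ} N.~Karpov, M.~Pilipczuk, and A.~Zych-Pawlewicz, \emph{An
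exponential lower bound for cut sparsifiers in planar graphs}, Algorithmica, 81
(2019).
\bibitem{KPR} P.~Klein, S.~A. Plotkin, and S.~Rao, \emph{Excluded minors, network
decomposition, and multicommodity flow}, Proc.\ STOC, 1993.
\bibitem{Kos} A.~V. Kostochka, \emph{Lower bound of the Hadwiger number of graphs
by their average degree}, Combinatorica, 4 (1984).
\bibitem{KM} R.~Krauthgamer and R.~Mosenzon, \emph{Exact flow sparsification
requires unbounded size}, Proc.\ SODA, 2023. arXiv:2207.07363.
\bibitem{LN} J.~R. Lee and A.~Naor, \emph{Extending Lipschitz functions via
random metric partitions}, Invent.\ Math., 160 (2005).
\bibitem{LM} F.~T. Leighton and A.~Moitra, \emph{Extensions and limits to vertex
sparsification}, Proc.\ STOC, 2010.
\bibitem{Moi} A.~Moitra, \emph{Approximation algorithms for multicommodity-type
problems with guarantees independent of the graph size}, Proc.\ FOCS, 2009.
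\bibitem{Rac} H.~R\"acke, \emph{Optimal hierarchical decompositions for
congestion minimization in networks}, Proc.\ STOC, 2008.
\bibitem{Sch} A.~Schrijver, \emph{Combinatorial Optimization: Polyhedra and
Efficiency}, Springer, 2003.
\bibitem{Tho} A.~Thomason, \emph{An extremal function for contractions of
graphs}, Math.\ Proc.\ Cambridge Philos.\ Soc., 95 (1984).
\bibitem{Wah} M.~Wahlstr\"om, \emph{Quasipolynomial multicut-mimicking networks
and kernels for multiway cut problems}, ACM Trans.\ Algorithms, 18 (2022).
\end{thebibliography}

\end{document}
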